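# Capture, Exchange and Oscillation in the Planar Three-Body Problem with Arbitrary Masses

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that for any three positive masses, at negative energy and small nonzero angular momentum, the planar three-body problem has collision-free solutions which throw out the three bodies in any prescribed order, to prescribed large distances. The sequence of excursions may be infinite. It may also begin with the arrival of any body from infinity and end with the escape of any body, at prescribed speeds. It follows that, for every choice of masses, each of Chazy's negative-energy types of past motion combines with each type of future motion, including all the combinations which involve an exchange. The proof follows orbits of the reduced, regularized and blown-up flow from triple collision to infinity and back.

## 1. Introduction and History

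Three bodies with negative energy cannot all move apart. When the system is large it consists of a binary and a distant third body. The third body may escape or it may fall back. If it falls back, the next body to leave may be a different one.

Chazy [3] sorted the possible endings into classes. Body $j$ may escape with positive speed ($HE_j$) or with zero limiting speed ($PE_j$). The motion may be bounded ($B$). Or it may be oscillatory ($OS$), which means that the size is unbounded but does not tend to infinity. The same classes describe the past, and Chazy asked which pasts go with which futures.

In this paper we answer the question at negative energy for arbitrary masses. Every combination occurs, with every choice of the labels, and it occurs for solutions without collisions. In fact the whole history of ejections can be prescribed.

Sitnikov [19] found the first oscillatory motions. Alekseev [1, 2] explained them by symbolic dynamics and produced the various combinations of past and future for special masses. For the collinear problem there is a detailed theory, due to McGehee [10], Meyer and Wang [11] and others. Collinear solutions of negative energy have collisions, however, and the middle body can never escape.

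Moeckel [13] constructed chaotic orbits of the planar problem with small angular momentum by shadowing cycles of restpoints at triple collision. In [14] he added excursions near infinity and obtained oscillatory motions. As noted in [6], these results cover a large set of masses, but not a generic one. Moeckel and Montgomery [16] showed that for nearly equal masses the orbits of [13] can be kept away from binary collision.

Guardia, Martín, Paradela and Seara [6] worked at large angular momentum. They obtained all combinations of $HE_3$, $PE_3$, $B$ and $OS$ under the sole assumption $m_1\ne m_2$. In their solutions bodies 1 and 2 form a nearly circular binary for all time, so there is no exchange.

Our scheme is that of [13, 14]: restpoint connections, spirals meeting their mirror images, and windows in the spirit of Easton [5]. Our contribution is to establish every link of the scheme for all masses and for each of the three bodies, and to exclude binary collisions. The setting is the reduced, regularized and blown-up flow of Moeckel and Montgomery [15].

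Section 2 states the results. In section 3 we show that small angular momentum joins Lagrange collision orbits to Lagrange ejection orbits. In section 4 we use the regularized shape sphere to find a collision-free connection from a Lagrange restpoint to an Euler restpoint. Sections 5 and 6 follow collinear orbits from there to infinity. These have infinitely many binary collisions, and an estimate which is uniform in the masses shows that the nearby orbits we need miss all of them. Sections 7 and 8 assemble the pieces using Brouwer degree.

## 2. Itineraries and Final Motions

Fix masses $m_1,m_2,m_3>0$ with sum $M$ and put the center of mass at the origin. By scaling we may take the energy to be $-1$. Let $c$ be the angular momentum, $r^2$ the moment of inertia, and $\rho_j$ the distance from body $j$ to the center of mass of the other two.

**Definition 1.** An *itinerary* is a sequence of at least two terms, which may be finite or infinite in either direction. The first term, if there is one, is an *arrival* $(j,p)$. The last term, if there is one, is an *escape* $(j,p)$. All other terms are *excursions* $(j,R)$. Here $j\in\{1,2,3\}$, $p\ge0$ and $R>0$.

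A solution *realizes* the itinerary with constant $C$ if the time axis is divided into consecutive intervals, one for each term, such that:

- $r\le Cc^2$ at the division points;
- on an interval with label $j$, the other two bodies stay within distance $C$ of each other;
- during an excursion, $R\le\max\rho_j\le 2R$;
- for an arrival or an escape, $\rho_j\to\infty$ and $|\dot\rho_j|\to p$ as $t\to-\infty$ or $t\to+\infty$, respectively.

**Theorem 1.** *For any positive masses and any $p_{\max}>0$ there are $c_0,R_0,C>0$ with the following property. If $0<|c|<c_0$, then every itinerary with all $R\ge R_0$ and all $p\le p_{\max}$ is realized by a solution of energy $-1$ and angular momentum $c$ which is defined for all time and has no collisions. A periodic itinerary is realized by such a solution which is periodic modulo rotations.*

Divide the oscillatory motions into the classes $OS_j$, where the two bodies other than $j$ stay at bounded distance, and the class $OS_*$, where all three mutual distances are unbounded. Together with $HE_j$, $PE_j$ and $B$ this makes eleven classes.

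**Theorem 2.** *For any positive masses, any negative energy and all sufficiently small $c\ne0$, each of the $121$ combinations of a past class and a future class contains a collision-free solution.*

*Proof.* The two halves of an itinerary can be chosen independently. A terminal $(j,1)$ gives $HE_j$ and a terminal $(j,0)$ gives $PE_j$. An infinite sequence with bounded $R$ gives $B$. If $R\to\infty$ we get $OS_j$ by using only the label $j$, and $OS_*$ by alternating two labels. ∎

The rest of the paper proves theorem 1.

### 2.1. The blown-up flow

Let $s$ be the point of the shape sphere, which carries the Fubini–Study metric, and write the potential as $U=V(s)/r$. Put $v=\sqrt r\,\dot r$, $w=r^{3/2}\dot s$ and $\omega=c/\sqrt r$, and let a prime denote $r^{3/2}\,d/dt$. The reduced equations of [15] are

$$
\begin{aligned}
r'&=vr, & v'&=\tfrac12v^2+|w|^2+\omega^2-V, & \omega'&=-\tfrac12v\omega,\\
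s'&=w, & w'&=\nabla V-\tfrac12vw-2\omega\, iw,
\end{aligned}\tag{1}
$$

where $w'$ is the covariant derivative. The energy relation is

$$\tfrac12(v^2+\omega^2+|w|^2)-V=-r.\tag{2}$$

We use two facts from [15]. First, after passing to Lemaitre's four-fold cover of the shape sphere and changing the timescale, the flow is real analytic at the binary collisions, including those with $r=0$. Closed sets on which $r,v,\omega$ are bounded become compact.

Second, the collinear shapes lift to three orthogonal great circles, one for each choice of middle body. When $\omega=0$, a solution tangent to one of these circles is collinear for all time. Until section 8 we continue solutions through binary collisions by this regularization.

On $\{\omega=0\}$ the function $F=\frac12v^2+r$ satisfies

$$F=V-\tfrac12|w|^2,\qquad F'=\tfrac12v|w|^2.\tag{3}$$

On the collision manifold $\{r=\omega=0\}$ we have $v'=\frac12|w|^2$. So a forward orbit there either converges to a restpoint or has $v\to\infty$.

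The restpoints lie over the two Lagrange and the three Euler central configurations. We use the same letter for a central configuration and for its restpoint with $v>0$. Orbits with $r>0$ in the unstable manifold of such a restpoint are *ejection orbits*.

## 3. Passing Triple Collision

Let $L$ be either Lagrange configuration. It is a minimum of $V$, and by Siegel's computation [18] the matrix $D=\operatorname{Hess}V(L)/V(L)$ has eigenvalues

$$\tfrac32\Big(1\pm\sqrt{1-3(m_1m_2+m_2m_3+m_3m_1)/M^2}\Big).$$

So in suitable orthonormal coordinates $D=\operatorname{diag}(3\theta,3-3\theta)$ with $0<\theta<1$. The unstable manifold $W^u(L)$ lies in $\{\omega=0\}$ and has local coordinates $(r,s)$.

Suppose $c>0$. Let $J=r\dot r$ and define $u$ by $J=c\sinh u$. With $\Omega^2=v^2+\omega^2$ and $\beta=J^2+c^2$ we have

$$v=\Omega\tanh u,\qquad \omega=\Omega\operatorname{sech}u,\qquad r=\beta/\Omega^2,\qquad u'=(V-2r)/\Omega .$$

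Take a chart centered at $L$ and put $X=(s,w)$. For small $X$ and $r$, relation (2) determines $\Omega$ as a smooth function of $X$ and $\beta$. Then (1) becomes

$$\frac{dX}{du}=\mathcal F(X,\tanh u,\operatorname{sech}u,\beta),\qquad \beta=c^2\cosh^2u,\tag{4}$$

where $\mathcal F$ is smooth and vanishes at $X=0$.

Let $dX/du=A(u)X$ be the linearization at $X=0$, $\beta=0$. In the variable $\sigma=\sinh u$ it reads

$$\big((1+\sigma^2)s_\sigma\big)_\sigma+4is_\sigma=2Ds.\tag{5}$$

The limits $A(\pm\infty)$ correspond to $s_{uu}\pm s_u=2Ds$. They are hyperbolic, and their stable and unstable spaces are graphs over the $s$-plane.

**Lemma 1.** *The equation $dX/du=A(u)X$ has no nonzero solution bounded on $\mathbb R$.*

This is a parabolic version of the nondegeneracy of the Lagrange orbits studied in [7, 8]. We give a direct proof, based like those results on comparison with the Kepler problem.

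*Proof.* A bounded solution $s=x+iy$ has $s$ and $\sigma s_\sigma$ of order $|\sigma|^{-\kappa}$ for some $\kappa>1$. Multiplying (5) by $s$ and integrating gives $Q_D(s)=0$, where

$$Q_D(s)=\int_{\mathbb R}(1+\sigma^2)|s_\sigma|^2+4(xy_\sigma-yx_\sigma)+2\langle Ds,s\rangle\,d\sigma .$$

Let $Q$ be the same form with $D=\operatorname{diag}(3,0)$. Then $Q_D(s)=\theta Q(s)+(1-\theta)Q(is)$. Moreover

$$Q(s)=\int_{\mathbb R}\big((\sigma y-x)_\sigma\big)^2+(\sigma x_\sigma+y_\sigma+3x)^2\,d\sigma,$$

since the two integrands differ by the derivative of $\sigma y^2+3\sigma x^2+2xy$. Hence $Q(s)=Q(is)=0$. Together with the decay, this gives $\sigma y-x=0$ and $\sigma x+y=0$, so $s=0$. ∎

**Lemma 2.** *Let $K\subset W^u(L)\cap\{r>0\}$ be a compact set whose backward orbits have no binary collisions. For small $c>0$ and $z^-,z^+\in K$ there is a collision-free orbit segment of angular momentum $c$, depending continuously on $(z^-,z^+)$, with the following properties. Its size is uniformly bounded and drops to $O(c^2)$. As $c\to0$, its final state tends to $z^+$ and its initial state tends to the time reverse of $z^-$, uniformly on $K\times K$.*

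*Proof.* By lemma 1 and the hyperbolicity of its limits, $A(u)$ has an exponential dichotomy on $\mathbb R$ (see [4]). Since the limiting subspaces are graphs over the $s$-plane, the problem

$$dX/du=A(u)X+Y(u),\qquad s(\pm T)=x^\pm$$

has a unique solution for large $T$. It satisfies $\sup|X|\le C(|x^-|+|x^+|+\sup|Y|)$, with $C$ independent of $T$.

Fix a small $J_0$ and define $T$ by $c\sinh T=J_0$. On $[-T,T]$ the remainder $\mathcal F-AX$ vanishes at $X=0$ and has Lipschitz constant $O(|X|+J_0^2+c^2)$. By contraction, (4) has a unique small solution with $s(\pm T)=x^\pm$, depending continuously on $x^\pm$. This holds for $x^\pm$ in a disk which does not depend on $J_0$ or $c$. At $u=0$ we have $r=c^2/\Omega^2$.

The same argument applies on $(-\infty,0]$ to $dX/du=\mathcal F(X,1,0,J_0^2e^{2u})$ with $s(0)=x^+$. This is the equation for $c=0$, with $J=J_0e^u$. If $J_0$ is small, the ejection orbit through each $z^+\in K$ is its unique small solution for some $x^+$ depending continuously on $z^+$. Define $x^-$ from $z^-$ in the same way.

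Shift the solutions on $[-T,T]$ so that they end at $u=0$, and let $c\to0$. Every subsequential limit is a small solution of the half-line problem. By uniqueness, the states at $J=J_0$ converge uniformly to those of the ejection orbits. The other end is symmetric. Finally, extend the segment at each end by the time the ejection orbit takes to reach $z^\pm$. ∎

## 4. From Lagrange to Euler

Through section 7 we concentrate on ejecting one given body. Call it body 3, and label the others so that $m_2\le m_1$. Let $E$ be the Euler configuration with body 2 in the middle.

We work on $\{\omega=0\}$. Let $\nu\in\mathbb R^2$ denote the components of $(s,w)$ normal to the collinear states, and put $v_E=\sqrt{2V(E)}$. The following fact is known (see [17]), and we include a short proof.

**Lemma 3.** *The eigenvalues at $E$ in the $\nu$ directions are $v_E(-\frac14\pm i\varpi)$ with $\varpi>0$.*

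*Proof.* Let $r_{12}=a$ and $r_{23}=b$, with $a+b=1$. The multiplier of the central configuration is

$$\lambda=\frac{m_1+m_2}{a^3}-m_3\frac{1+b}{b^2}=\frac{m_2+m_3}{b^3}-m_1\frac{1+a}{a^2}=m_1+m_3+\frac{m_2}{a^2}+\frac{m_2}{b^2}.$$

The matrix of transverse restoring accelerations has eigenvalues $0,\lambda,\lambda(1+d)$, and its trace is $\sum_{i<j}(m_i+m_j)/r_{ij}^3$. Adding the first two formulas for $\lambda$ gives

$$\lambda d=m_1(1+a^{-1}+a^{-2})+m_3(1+b^{-1}+b^{-2}).$$

If $b\ge a$, the third formula gives $\lambda\le2\lambda d$. If $b<a$, the last two formulas give $m_2/b^2<m_2a/b^3\le m_1(1+a^{-1}+2a^{-2})$, and so $\lambda\le3\lambda d$. Thus $d\ge1/3$.

The normal variational equation is $s''+\frac12v_Es'+dV(E)s=0$, with exponents $\frac14v_E(-1\pm\sqrt{1-8d})$. ∎

Along its collinear arc, $V$ has a nondegenerate minimum at $E$. So $W^u(E)$ is two-dimensional and collinear, while $W^s(E)$ is a hypersurface in the collision manifold. The same description of the invariant manifolds holds at the other two Euler restpoints.

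Choose an analytic function $y$ near $E$ such that $W^s_{loc}(E)=\{r=y=0\}$ and such that, on $W^u_{loc}(E)$, $y$ is the Euler value of $r_{12}/\rho_3$ minus its actual value. Then $(r,y)$ are coordinates on $W^u_{loc}(E)$.

Connections from $L$ to $E$ were studied in [12]. We need one without binary collisions.

**Lemma 4.** *There is an arc $\gamma(x)$, $|x|\le x_0$, in $W^u(L)\cap\{r=0\}$, as close to $E$ as we like, on which $y$ has the sign of $x$. The orbit of $\gamma(0)$ runs from $L$ to $E$ without binary collision.*

*Proof.* Let $S$ be a small analytic circle around $L$ in $W^u(L)\cap\{r=0\}$. Along its orbits $V\ge v^2/2>V(L)$, so their shapes stay in the annulus obtained by deleting both Lagrange points. The shapes of $S$ wind once around this annulus.

Let $\mathcal C$ be the closed arc of the equator complementary to the open arc of shapes with body 2 in the middle. Stop each orbit when its shape first meets $\mathcal C$. On the regularized sphere, the complement of $\mathcal C$ lifts to a lune bounded by two of the collinear circles. Noncollinear orbits cross these transversely, so the stopped flow is continuous. Hence at every time the stopped shapes form a loop which winds once around the annulus.

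Let $Z\subset S$ consist of the points whose orbits converge to $E$ without being stopped. Let $\mathfrak m$ be the meridian joining the Lagrange points through $E$. An orbit starting outside $Z$ is stopped, or has $v\to\infty$, or converges to another Euler restpoint. In each case all nearby stopped orbits stay away from $\mathfrak m$ after some fixed time. The first case is clear. In the second, $V\ge v^2/2$ confines the shape near a binary collision. In the third, nearby orbits remain near that restpoint or follow one of its unstable branches, and these branches have shapes in $\mathcal C$ and $v\to\infty$. In particular $Z$ is closed.

Near a point of $Z$, evaluating $y$ at a fixed late time gives an analytic function on $S$. Its zeros belong to $Z$. The other nearby orbits follow the unstable branch of $E$ selected by the sign of $y$. On such a branch $V>V(E)$ and $v\to\infty$, so the shape stays on the half-arc between $E$ and one collision point, and tends to that point. Thus $Z$ is locally the zero set of an analytic function. It is not all of $S$, since the loop cannot shrink to $E$. So $Z$ is finite.

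Suppose $y$ changes sign at no point of $Z$. At a late time, a small interval around each point of $Z$ is mapped into a thin neighborhood of a single half-arc, with both ends near the collision point. This piece of the loop can be pushed off $\mathfrak m$. By compactness the rest of the loop misses $\mathfrak m$. The winding number is then zero, a contradiction. So $y$ changes sign at some point of $Z$, and we flow a short arc around that point forward. ∎

## 5. The Neighborhood of Infinity

Put $m=m_1+m_2$, $\mu_1=m_1m_2/m$ and $\mu_2=mm_3/M$. Introduce the complex Jacobi vectors

$$\xi=q_2-q_1,\qquad \eta=q_3-(m_1q_1+m_2q_2)/m=\rho\,\hat\eta,\qquad\rho=\rho_3 .$$

Write $\ddot\xi=-m\xi/|\xi|^3+\Phi$, where $\Phi$ is the tidal acceleration. Define

$$g=\xi\wedge\dot\xi,\qquad e=-\frac{ig\dot\xi}{m}-\frac{\xi}{|\xi|},\qquad \delta=-\operatorname{im}(e\,\overline{\hat\eta}).$$

Thus $g$ is the angular momentum of the binary per unit mass, $e$ is its Laplace vector, and $\delta$ measures the tilt of its axis relative to $\eta$. These are continuous through collisions of the binary, and $g=0$ at each such collision.

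Let $u=\dot\xi\cdot\hat\eta$ and $\kappa=m_3|\xi|\rho\,(r_{23}^{-3}-r_{13}^{-3})$. The sine of the angle from $\eta$ to $\xi$ is $\delta-gu/m$. Also $\dot e=-i(\dot g\dot\xi+g\Phi)/m$, and $\hat\eta$ turns at the rate $(c-\mu_1g)/(\mu_2\rho^2)$. This gives the exact equations

$$\dot g=-\kappa\Big(\delta-\frac{gu}{m}\Big),\qquad \dot\delta=\frac{\dot g\,u+g\,\Phi\cdot\hat\eta}{m}+(e\cdot\hat\eta)\frac{c-\mu_1g}{\mu_2\rho^2}.\tag{6}$$

Along an orbit with $c=0$ we regard (6) as a homogeneous linear system for $(\delta,g)$. Since $\kappa=O(|\xi|^2)$, its coefficients are continuous through collisions of the binary.

Assume $|c|\le1$ and fix a large $R_1$. In the region $\{\rho>R_1,\ |\xi|<\rho/2\}$ the energy of the binary is at most $-1/2$. So $\xi$ and $g$ are bounded there, the coefficients in (6) are $O(\rho^{-2})$, and

$$\ddot\rho=-M\rho^{-2}+O(\rho^{-3}).\tag{7}$$

Let $\mathcal O$ be the open set of states whose orbits reach this region with $\dot\rho>0$ all the way and with no collision involving body 3. Such an orbit either comes to a first zero of $\dot\rho$, at some $\rho=\rho_{\max}$, or has $\rho\to\infty$ and $\dot\rho\to p\ge0$. We call that zero, or $t=\infty$, its *end*. Define $f=-M/\rho_{\max}$ in the first case and $f=p^2/2$ in the second.

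**Lemma 5.** *The function $f$ and the value $\zeta$ of $(\delta,g)$ at the end are well defined and continuous on $\mathcal O$. For $c=0$, so is the fundamental matrix of (6) at the end, and it is invertible. Between $\rho=R$ and the end, $(\delta,g)$ changes by $O(R^{-1/2})$, and for $c=0$ the transition matrix is $\mathrm{Id}+O(R^{-1/2})$.*

*Proof.* By (7), the quantity $\frac12\dot\rho^2-M/\rho$ changes by $O(R^{-2})$ between $\rho=R$ and the end, where it equals $f$. Over the same stretch $\dot\rho$ decreases by $O(R^{-1/2})$. Since $\ddot\rho\le-M/(2\rho^2)$, we get $\int\rho^{-2}dt=O(R^{-1/2})$. This proves the tail estimates. They imply continuity at escaping states, and at the other states the end is a transverse zero of $\dot\rho$. ∎

**Definition 2.** A state in $\mathcal O$ is *clean* if $f\ge0$, its forward orbit has no collision, and $g\ne0$ at the end.

By the tail estimate, all states near a clean one are free of collisions up to their ends.

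We also need the phase of the binary. Work in a small neighborhood of a collinear state with $f=0$. For $\rho>R_1$ the osculating ellipse of the binary then has eccentricity near 1, so its eccentric anomaly has a continuous lift. When $f<0$, let $2\pi N$ be the value of this lift at the end, and put $k=N/\rho_{\max}^{3/2}$.

As $f\to0^-$, (7) shows that the time to the end is $(\pi/\sqrt{8M}+o(1))\rho_{\max}^{3/2}$. The energy of the binary is $-1+O(1/\rho)$, and its mean anomaly advances at the osculating mean motion up to $O(\rho^{-3})$. The two anomalies differ by at most 1. So $k$ tends uniformly to a constant $k_0>0$. Setting $k=k_0$ where $f\ge0$ makes $k$ continuous. We shrink the neighborhood so that $|k-k_0|<k_0/10$.

Let $\mathcal R$ be the reversing symmetry $q(t)\mapsto\overline{q(-t)}$. It preserves $c,\rho,g$, and it reverses $\dot\rho$, $\delta$, the anomaly and the orientation of the triangle. At a distant end, the reduced state is determined by $c,\rho,g,\delta$ and the anomaly, since the energy relation then fixes the energy of the binary. Suppose two states $z,z'$ of our neighborhood have the same $c$ and satisfy

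$$f=f'<0,\qquad N+N'\in\mathbb Z,\qquad \delta+\delta'=0,\qquad g=g',\tag{8}$$

where all quantities are taken at the ends and primes refer to $z'$. Then the reduced orbit of $z$ goes out to its end and comes back through $\mathcal Rz'$.

## 6. Collinear Ejection

Fix a small $d_0>0$. For $0<\alpha<\pi$ let $\Gamma(\alpha)$ be the point of $W^u_{loc}(E)$ with $(y,r)=d_0(\cos\alpha,\sin\alpha)$. The homothetic orbit is $\alpha=\pi/2$.

On these collinear orbits we take $\xi\ge0$ real and measure $t$ from the triple collision. We have $r_{23}=\rho-m_1\xi/m$ and $r_{13}=\rho+m_2\xi/m$, and

$$\Phi=m_3(r_{23}^{-2}-r_{13}^{-2}),\qquad \ddot\rho=-\frac Mm\Big(\frac{m_1}{r_{13}^2}+\frac{m_2}{r_{23}^2}\Big)\le-\frac M{\rho^2}.\tag{9}$$

For $\xi>0$, the function $\Phi$ is positive and decreasing in $\rho$.

### 6.1. The escape speed

Let $\alpha<\pi/2$. We claim that, as long as $\dot\rho>0$, the ratio $\xi/\rho$ stays below its Euler value. In particular $r_{23}/\rho$ is bounded below.

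While $r$ increases, (3) gives $V\ge F>V(E)$, so the shape cannot cross $E$. This covers the time up to the first zero $t_0$ of $\dot\xi$. Put $X=\xi(t_0)$. We have $\ddot\xi(t_0)<0$, since otherwise $\ddot\xi=0$ and $\dddot\xi=\Phi_\rho\dot\rho<0$ at $t_0$, which would make $\dot\xi$ negative just before. After $t_0$ consider

$$Y=\tfrac12\dot\xi^2-\frac m\xi+\frac mX+\int_\xi^X\Phi(\xi_1,\rho)\,d\xi_1 .$$

It vanishes at $t_0$, is continuous through collisions, and decreases while $\xi<X$ and $\dot\rho>0$. So $\xi$ cannot return to $X$, and the claim follows.

Before $t_0$ the quantity $\frac12\dot\xi^2-m/\xi$ increases. Thus, as long as $\dot\rho>0$,

$$\xi\le X,\qquad \dot\xi^2\le2m(1/\xi-1/X).\tag{10}$$

**Lemma 6.** *There is $\alpha_*\in(0,\pi/2)$ such that $\Gamma(\alpha)\in\mathcal O$ and $f(\Gamma(\alpha))\ge0$ for $0<\alpha\le\alpha_*$. The function $f(\Gamma(\alpha))$ tends to $\infty$ as $\alpha\to0$. It has an isolated zero at $\alpha_*$, where it changes sign.*

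*Proof.* Call $\alpha<\pi/2$ escaping if $\dot\rho>0$ for all time. In that case $\rho\to\infty$ by (9), and $\xi$ is bounded because $U\ge1$. So $t_0$ exists, $\Gamma(\alpha)\in\mathcal O$ and $f\ge0$.

On the branch $\alpha=0$ of the collision manifold, $v$ increases to $\infty$. So for small $\alpha$ the orbit expands to a state with $r$ small and $v$ large. There $\rho$ is comparable to $r$, and the energy relation gives $\xi\dot\xi=O(\sqrt r)$. Since $\sqrt r\,v=\mu_2\rho\dot\rho+\mu_1\xi\dot\xi$, the product $\sqrt\rho\,\dot\rho$ is large. By (9), $\dot\rho$ was positive at all earlier times. Afterwards $\ddot\rho\ge-C/\rho^2$ while $\dot\rho>0$. Hence $\alpha$ is escaping, and $f\to\infty$ as $\alpha\to0$.

Values near $\pi/2$ are not escaping. A limit of escaping values has $\dot\rho\ge0$ for all time, and so is escaping by (9). Let $(0,\alpha_*]$ be the largest interval of escaping values. Points with $f<0$ accumulate at $\alpha_*$, so $f(\Gamma(\alpha_*))=0$.

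McGehee [9] proved that, in the collinear problem at fixed negative energy, the parabolic orbits form a real analytic submanifold near infinity. Our analytic curve of orbits does not lie in it near $\alpha_*$. So the zero is isolated, and $f$ changes sign there. ∎

### 6.2. Missing the collisions

Along a collinear orbit, (6) describes the normal variations. It takes the form

$$\dot\delta=-a\delta+bg,\qquad\dot g=-\kappa\delta+ag,\qquad a=\frac{\kappa\dot\xi}m,\quad b=\frac{\kappa\dot\xi^2}{m^2}+\frac\Phi m+\frac{\mu_1}{\mu_2\rho^2}.\tag{11}$$

The next lemma says that a variation which is aligned at infinity misses every collision.

**Lemma 7.** *Let $0<\alpha\le\alpha_*$. A nonzero solution of (11) along the orbit of $\Gamma(\alpha)$ with $\delta(\infty)=0$ has $g\ne0$ at every binary collision and at $t=\infty$.*

*Proof.* The last assertion follows from the invertibility in lemma 5. For the rest, it suffices to show that a solution with $(\delta,g)=(1,0)$ at a collision has $\delta(\infty)>0$.

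Change units so that $X=1$ and $m=1/2$, and let $\lambda=m_3/M$. By (10), $\dot\xi^2\le(1-\xi)/\xi$, so all binary collisions occur at times $t\ge\pi$. By (9), $\frac12\dot\rho^2-M/\rho$ decreases to $f\ge0$, and hence $\rho^3\ge9Mt^2/2$. Therefore

$$\frac{m_3}{\rho^3}\le\frac{2\lambda}{9t^2},\qquad\frac1\rho\le0.356\,(1-\lambda)^{1/3}\Big(\frac\pi t\Big)^{2/3}.$$

Let $K$ be the value of the increasing function $((1-x)^{-3}-1)/(3x)$ at $x=0.356(1-\lambda)^{1/3}$. Then $K<2.6$ always, and $K<1.8$ if $\lambda\ge3/4$. So $\lambda K<2$.

Since $r_{13}-r_{23}=\xi$ and $r_{23}\ge\rho-\xi$, convexity gives, for $t\ge\pi$,

$$0\le\kappa\le\frac{3Km_3\xi^2}{\rho^3}\le\frac{2\lambda K\xi^2}{3t^2},\qquad0\le\Phi\le\frac{2Km_3\xi}{\rho^3}\le\frac{4\lambda K\xi}{9t^2}.$$

Also $\mu_1/\mu_2\le1/(4\lambda)$. It follows that

$$|a|\le\frac{4\lambda K}{3t^2}\,\xi^{3/2}(1-\xi)^{1/2},\qquad 0<b\le\frac{8\lambda K}{9t^2}\,\xi(4-3\xi)+\frac1{4\lambda\rho^2}.$$

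On $[0,1]$ we have $\xi^{3/2}(1-\xi)^{1/2}<0.325$ and $\xi(4-3\xi)\le4/3$. Integrating over $[\pi,\infty)$ gives

$$\int\kappa\le0.213\,\lambda K,\qquad\int|a|\le0.14\,\lambda K,\qquad\int b\le0.38\,\lambda K+\frac{0.3}\lambda .$$

So, whatever the masses,

$$e^{2\int|a|}\int\kappa\int b\le e^{0.56}\,(0.213)\,(0.38\cdot4+0.3\cdot2.6)<0.9 .$$

Let $A$ be the integral of $a$ from the given collision, and put $\tilde\delta=e^A\delta$ and $\tilde g=e^{-A}g$. Then $\dot{\tilde\delta}=e^{2A}b\tilde g$ and $\dot{\tilde g}=-e^{-2A}\kappa\tilde\delta$. As long as $\tilde\delta>0$ we have $\tilde g\le0$ and $\tilde\delta\le1$. Integrating twice gives $\tilde\delta\ge1-0.9$. So this bound holds forever, and $\delta(\infty)>0$. ∎

## 7. Windows

We now combine the connection of section 4 with the collinear orbits. In this section $c=0$.

Choose $I=[\alpha_1,\alpha_2]$ with $\alpha_1<\alpha_*<\alpha_2$ such that $\Gamma(I)\subset\mathcal O$, $f(\Gamma(\alpha_1))>p_{\max}^2/2$, and $f(\Gamma(\alpha))<0$ on $(\alpha_*,\alpha_2]$.

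Extend the arc of lemma 4 to a continuous family $\gamma(x,\varepsilon)\in W^u(L)$ with $r=\varepsilon$. For small $\varepsilon>0$ the orbit of $\gamma(x,\varepsilon)$ passes $E$ and crosses $\{r^2+y^2=d_0^2\}$ transversely. Let $z(x,\varepsilon)$ be the crossing point and $\alpha(x,\varepsilon)\in(0,\pi)$ its polar angle in the $(y,r)$-plane. If $x_0$ and $\varepsilon$ are small, the backward orbit of $z$ has no binary collision.

As $\varepsilon\to0$, the angle $\alpha$ tends to $0$ for $x>0$ and to $\pi$ for $x<0$, uniformly away from $x=0$. So if $\varepsilon\to0$ with $\alpha\in I$, then $x\to0$, the passage time tends to infinity, and $z-\Gamma(\alpha)\to0$. Put $\varphi=\varpi\log(1/\varepsilon)$.

**Lemma 8.** *There is a continuous invertible matrix $H(\alpha)$ such that, uniformly as $\varepsilon\to0$ with $\alpha\in I$,*

$$\zeta(z)=\varepsilon^{1/4}\big(Z(\alpha,\varphi)+o(1)\big),\qquad Z(\alpha,\varphi)=H(\alpha)(\cos\varphi,\sin\varphi).$$

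*Moreover there is $\chi>0$ such that, for small $\varepsilon$, every such $z$ with $f\ge0$ and with $|\delta|\le\chi|g|$ at the end is clean.*

*Proof.* Near $E$ we can use $\log r$ as the time. The set $\nu=0$ is invariant. So by lemma 3, in a suitable complex coordinate on the $\nu$-plane, $\tilde\nu=r^{1/4}\nu$ satisfies

$$d\tilde\nu/d\log r=(i\varpi+B)\tilde\nu,$$

where the real matrix $B$ is bounded by a constant times the distance to $E$.

Since $E$ is hyperbolic, this distance decays exponentially away from the two ends of the passage. Split the passage into two end pieces of fixed large length and a middle piece. On the middle piece the transition matrix is as close as we like to the rotation generated by $i\varpi$. On the end pieces it converges to the transition matrices along the orbits of $\gamma(0)$ and $\Gamma(\alpha)$, and $B$ is integrable along these orbits.

Letting the length of the end pieces grow, we find that the full transition matrix is $H_1(\alpha)e^{i\varphi}H_0+o(1)$, with $H_0,H_1$ invertible and $H_1$ continuous. The initial value of $\tilde\nu$ is $\varepsilon^{1/4}(\nu(\gamma(0))+o(1))$. Here $\nu(\gamma(0))\ne0$, because this orbit comes from $L$.

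Near $\Gamma(I)$, both $\nu$ and $(\delta,g)$ are coordinates normal to the collinear states. Changing from one to the other and applying lemma 5 gives the formula for $\zeta$.

If the last assertion failed, there would be a sequence of states, not clean, with $f\ge0$, $\varepsilon\to0$ and $\delta/g\to0$ at the end. Along a subsequence $\alpha$ converges, necessarily to a value at most $\alpha_*$, and $\varphi$ converges modulo $2\pi$. By lemma 5, $\varepsilon^{-1/4}(\delta,g)$ converges uniformly for all forward time to a nonzero solution of (11) with $\delta(\infty)=0$. By lemma 7, the $g$-component of this solution is bounded away from zero for large $t$, and near each of the finitely many earlier collisions. At all other times $\xi$ is bounded away from zero. So the states are eventually clean, a contradiction. ∎

We use $(x,\varphi)$ as parameters and identify a parameter value with its state $z$. From now on $\delta$ and $g$ denote values at the end.

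**Lemma 9.** *There are bounded open sets $G_1,G_2\subset\mathbb R^2$, whose closures parametrize states in $\mathcal O$, with the following properties.*

1. *For each $p\in[0,p_{\max}]$, the map $(f-p^2/2,\ \delta)$ has no zero on $\partial G_1$ and has degree $\pm1$ on $G_1$.*
2. *The map $(z,z')\mapsto(f,\ f',\ \delta+\delta',\ g-g')$ has no zero on $\partial(G_2\times G_2)$ and has degree $\pm1$ on $G_2\times G_2$. The states of $\overline{G}_2$ lie in the neighborhood of $\Gamma(\alpha_*)$ where $k$ is defined.*
3. *All states occurring in zeros of these maps are clean.*

*Proof.* (1) Let $\vartheta(\alpha,\varphi)$ be a continuous argument of $Z$. It changes by $\pm2\pi$ when $\varphi$ increases by $2\pi$. Choose $\vartheta_0\equiv\pi/2\pmod{2\pi}$ and an interval of large values of $\varphi$ such that, for all $\alpha\in I$, the difference $\vartheta-\vartheta_0$ is greater than $1$ at one endpoint and less than $-1$ at the other. Let $\Pi$ be the product of $[-x_0,x_0]$ with this interval.

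On the part of $\Pi$ where $\alpha\in I$, lemma 8 gives a continuous argument $\theta$ of $\zeta$ with $|\theta-\vartheta|\le1/4$. Extend $(f-p^2/2,\ \theta-\vartheta_0)$ to all of $\Pi$ by Tietze's theorem. Keep the first component positive where $\alpha\le\alpha_1$ and negative where $\alpha\ge\alpha_2$. Keep $\theta$ within $1/4$ of $\vartheta$, with $\alpha$ replaced by the nearest point of $I$.

Each component now has opposite signs on one pair of opposite sides of $\Pi$, so the degree is $\pm1$. All zeros lie in

$$G_1=\{\alpha_1<\alpha<\alpha_2,\ |\theta-\vartheta_0|<1/2\}.$$

On the closure of this set $\delta=-|\zeta|\sin(\theta-\vartheta_0)$. Excision gives (1).

(2) Choose $\varphi_0$, arbitrarily large, so that $Z(\alpha_*,\varphi_0)$ lies on the positive $g$-axis. With $a=1/(4\varpi)$ put

$$(\delta_*,g_*)(\tau)=e^{-a\tau}Z(\alpha_*,\varphi_0+\tau).$$

Up to a constant factor, this spiral is the leading term of $\zeta$. We must show that it crosses its mirror image.

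Both components solve $Y_{\tau\tau}+2aY_\tau+bY=0$ with $b=1+a^2$, and $\delta_*$ has a simple zero at $\tau=0$. So $g_*$ is locally a function of $\delta_*$. If the linear term of this function vanishes, then after scaling the two components,

$$\delta_*=\tau-a\tau^2+\dots,\qquad g_*=1-\tfrac12b\tau^2+\tfrac13ab\tau^3+\dots=1-\tfrac12b\delta_*^2-\tfrac23ab\,\delta_*^3+\dots$$

In either case the odd part of the function has an isolated zero at which it changes sign. Therefore

$$\Psi(\tau,\tau')=\big(\delta_*(\tau)+\delta_*(\tau'),\ g_*(\tau)-g_*(\tau')\big)$$

has an isolated zero of index $\pm1$ at the origin.

Choose $\tau_0$ so that this is the only zero in $[-\tau_0,\tau_0]^2$, and so that $|\delta_*|<\chi g_*/2$ on $[-\tau_0,\tau_0]$. Let $I'\subset I$ be a short open interval around $\alpha_*$, and put

$$G_2=\{\alpha\in I',\ |\varphi-\varphi_0|<\tau_0\}.$$

Take $I'$ short and then $\varphi_0$ large. Then $f$ has opposite signs over the two ends of $I'$, and a constant multiple of $\zeta$ is as close as we like to $(\delta_*,g_*)$. Extend $f$ and $\zeta$ to the rectangle as before. The linear homotopy from the resulting map to $(x,x',\Psi)$ has no zeros on the boundary of the product of the two rectangles. Excision gives (2).

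(3) At all of these zeros $f\ge0$ and $|\delta|\le\chi|g|$, so lemma 8 applies. ∎

We call $G_1$ and $G_2$ the *windows* for body 3 at $L$. Reflection gives windows at the other Lagrange point. Since the ejected body was arbitrary, we have windows for each body and each orientation.

## 8. Realizing the Itineraries

*Proof of theorem 1.* By reflection we may assume $c>0$. Apply lemma 2 at each Lagrange point, with $K$ the union of the closures of its windows.

Call the gap between two consecutive terms of the itinerary a *junction*. Assign the two orientations to the junctions alternately. Each junction gets two unknowns:

- $z^+$ lies in a window for the body of the following term, with the orientation of the junction;
- $z^-$ lies in a window for the body of the preceding term, with the opposite orientation.

We use $\overline G_1$ for arrivals and escapes, and $\overline G_2$ for excursions. Because the orientations alternate, the two unknowns belonging to an excursion lie in the same window.

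For each junction, lemma 2 gives an orbit segment of angular momentum $c$ from a state $\mathcal R\hat z^-$ to a state $\hat z^+$. The states $\hat z^\pm$ depend continuously on $(z^-,z^+)$ and tend uniformly to $z^\pm$ as $c\to0$. We impose equations on these states.

For an arrival or an escape $(j,p)$ we require

$$f=p^2/2,\qquad\delta=0.\tag{12}$$

For an excursion $(j,R)$, let $n$ be the integer nearest to $2k_0(3R/2)^{3/2}$. We require

$$f=f'=-M\Big(\frac{k+k'}{n}\Big)^{2/3},\qquad\delta+\delta'=0,\qquad g=g'.\tag{13}$$

Here unprimed quantities refer to $\hat z^+$ at the preceding junction, and primed ones to $\hat z^-$ at the following junction.

Suppose (13) holds. Then both states have $\rho_{\max}=(n/(k+k'))^{2/3}$, which lies in $[R,2R]$ if $R_0$ is large. Also $N+N'=(k+k')\rho_{\max}^{3/2}=n$. So (8) holds, and the segments at the two junctions belong to one reduced orbit, which makes the required excursion. Similarly, (12) gives the required arrival or escape.

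It remains to solve the equations. As $c\to0$ and $R_0\to\infty$, the equations of each term converge uniformly to the corresponding map of lemma 9, which involves only the unknowns of that term. There are finitely many windows, and $p$ ranges over a compact interval. So we can choose $c_0$ and $R_0$, independently of the itinerary, with two properties.

First, the error in the equations of each term is smaller than the minimum norm of the limiting map on the boundary of its domain. Second, any solution gives states $\hat z^\pm$ so close to the compact set of clean states from lemma 9 that their orbits have no collisions up to their ends.

For a finite itinerary, the first property shows that the linear homotopy from our system to the product of the limiting maps has no zero on the boundary of the product of the domains. The degree is therefore $\pm1$, and a solution exists. For a periodic itinerary, take an even period and apply the same argument with cyclic indices. This gives a periodic orbit of the reduced flow.

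For an infinite itinerary, solve longer and longer truncations, closed off by arbitrary arrivals or escapes. Each unknown ranges over a compact set, and each equation is continuous and involves finitely many unknowns. A diagonal subsequence converges to a solution of all the equations.

By lemma 2 and the second property, the resulting orbit has no collisions. The duration of an excursion is bounded below, so the orbit is defined for all time. At each junction $r=O(c^2)$. The binary is bounded by the energy relation in the distant region, and by compactness of the windows elsewhere. Lifting the reduced orbit to the plane gives the required solution. ∎

*Remark.* The method gives no explicit value for $c_0$, and it gives neither uniqueness nor hyperbolicity of the realizing solutions. It does not apply at $c=0$, where the passage of lemma 2 is not available. It also says nothing about the measure of the oscillatory motions.

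## References

1. V. M. Alekseev, *Quasirandom dynamical systems I, II, III*, Math. USSR Sb. 5–7 (1968–69).
2. V. M. Alekseev, *Final motions in the three-body problem and symbolic dynamics*, Russian Math. Surveys 36 (1981).
3. J. Chazy, *Sur l'allure du mouvement dans le problème des trois corps quand le temps croît indéfiniment*, Ann. Sci. École Norm. Sup. 39 (1922), 29–130.
4. W. A. Coppel, *Dichotomies in Stability Theory*, Lecture Notes in Math. 629, Springer, 1978.
5. R. Easton, *Isolating blocks and symbolic dynamics*, J. Differential Equations 17 (1975).
6. M. Guardia, P. Martín, J. Paradela and T. M. Seara, *Hyperbolic dynamics and oscillatory motions in the 3 body problem*, arXiv:2207.14351.
7. X. Hu, Y. Long and S. Sun, *Linear stability of elliptic Lagrangian solutions of the planar three-body problem via index theory*, Arch. Ration. Mech. Anal. 213 (2014).
8. X. Hu and Y. Ou, *Collision index and stability of elliptic relative equilibria in planar n-body problem*, Comm. Math. Phys. 348 (2016).
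9. R. McGehee, *A stable manifold theorem for degenerate fixed points with applications to celestial mechanics*, J. Differential Equations 14 (1973), 70–88.
10. R. McGehee, *Triple collision in the collinear three-body problem*, Invent. Math. 27 (1974), 191–227.
11. K. Meyer and Q. Wang, *The collinear three-body problem with negative energy*, J. Differential Equations 119 (1995).
12. R. Moeckel, *Orbits near triple collision in the three-body problem*, Indiana Univ. Math. J. 32 (1983).
13. R. Moeckel, *Chaotic dynamics near triple collision*, Arch. Rational Mech. Anal. 107 (1989).
14. R. Moeckel, *Symbolic dynamics in the planar three-body problem*, Regul. Chaotic Dyn. 12 (2007), 449–475.
15. R. Moeckel and R. Montgomery, *Symmetric regularization, reduction and blow-up of the planar three-body problem*, arXiv:1202.0972.
16. R. Moeckel and R. Montgomery, *Realizing all reduced syzygy sequences in the planar three-body problem*, Nonlinearity 28 (2015); arXiv:1412.2263.
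17. R. Moeckel, R. Montgomery and H. Sánchez Morgado, *Free time minimizers for the planar three-body problem*, arXiv:1705.00723.
18. C. L. Siegel, *Der Dreierstoß*, Ann. of Math. 42 (1941), 127–168.
19. K. Sitnikov, *The existence of oscillatory motions in the three-body problem*, Soviet Physics Dokl. 5 (1960).
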